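\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\cA{{\cal A}}\def\cD{{\cal D}}\def\cE{{\cal E}}\def\cI{{\cal I}}
\def\cJ{{\cal J}}\def\cN{{\cal N}}\def\cS{{\cal S}}
\def\fh{{\mathfrak h}}\def\fp{{\mathfrak p}}\def\fq{{\mathfrak q}}
\def\rr{{\mathbb R}}\def\cc{{\mathbb C}}\def\zz{{\mathbb Z}}
\def\dd{{\rm d}}\def\e{{\rm e}}\def\ii{{\rm i}}\def\tr{{\rm tr}}
\def\CAR{{\rm CAR}}\def\Ep{{\rm Ep}}\def\Ent{{\rm Ent}}
\def\st{{\langle\,\cdot\,\rangle}}
\newcommand{\sus}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Ballistic transport through integrable interacting wires
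coupled to free leads}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.} We consider interacting electrons on a chain of $L$ sites whose
ends are coupled to non-interacting leads. For the Hubbard chain and the
spinless $t$--$V$ (XXZ) chain we prove that the steady current driven by a
temperature or voltage bias stays away from zero uniformly in $L$, so that the
laws of Fourier and Ohm fail. This holds at all positive temperatures, for any
strength of the repulsion and of the tunneling, and for all biases outside a
discrete set. We also prove that the junction of a free and an interacting
integrable half-chain carries a persistent current. Both results rest on a
theorem which does not require integrability: if the entropy production tends to
zero, then the state near each contact converges to the interacting KMS state at
the temperature and chemical potential of the adjacent lead. No perturbative
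expansion, Markov approximation or Bethe Ansatz is used.
\end{quote}

\section{Introduction}

A basic question about a conductor is how its current depends on its length $L$.
The laws of Ohm and Fourier predict a decay like $1/L$, while in a ballistic
conductor the current does not decay. For independent electrons the
Landauer-B\"uttiker formula reduces the question to spectral theory~\cite{BJLP}.
For an interacting sample between free leads, the formulas of Meir and
Wingreen~\cite{MW} and of Jauho, Wingreen and Meir~\cite{JWM} express the current
through non-equilibrium Green's functions, but these are unknown when the sample
is long.

Castella, Zotos and Prelov\v sek~\cite{CZP} proposed in 1995 that integrable
systems remain ideal conductors at positive temperature. Zotos, Naef and
Prelov\v sek~\cite{ZNP} then observed that in the XXZ and Hubbard chains the
currents overlap with a local conserved charge. By Mazur's
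inequality~\cite{Ma,IP} the Drude weight is therefore positive. However, the Drude
weight is a property of the isolated chain. Attaching reservoirs destroys the
conservation law, and the steady state is reached on a time scale on which this
cannot be ignored. Ballistic transport is widely expected to survive (see the
review~\cite{Be}), although numerical work has also suggested the
opposite~\cite{WB}. Even a single contact is delicate. For the junction of two
different integrable half-chains, simulations first indicated that the current
eventually vanishes~\cite{Bi1}. A later study of the XX--XXZ junction argued that
it should persist, but could not decide the matter numerically~\cite{Bi2}.

On the mathematical side, ballistic transport in quasi-free models is known
since~\cite{RLL}. Steady states of interacting samples coupled to free leads were
constructed for a fixed sample and a weak interaction~\cite{FMU,JOP,CMP1}.
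Cornean, Moldoveanu and Pillet~\cite{CMP2} established the Green's function
formalism at any interaction strength, for finite times. Even for a fixed
interacting sample, strict positivity of the entropy production has been obtained
in perturbative regimes or generically; see~\cite{AS,JP2} and
\cite[Section~12.4]{DJP}. Two results on interacting integrable chains are
closest to ours. Prosen~\cite{Pr} found ballistic spin transport in exact steady
states of the easy-plane XXZ chain, with the reservoirs replaced by special
Lindblad terms. Doyon~\cite{Do} considered an infinite homogeneous system whose
current is itself a conserved density. Under a regularity assumption on the
transient regime, he bounded the steady current from below by a difference of
`pressures', the pressure being the flux of that density.

In this paper we prove ballistic transport in the Hamiltonian setting
of~\cite{CMP2}. We take from~\cite{Do} the idea of comparing pressures. In a
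stationary state the flux of a conserved charge is constant along the wire. If
each end of the wire were in equilibrium with its lead, the two equilibrium
pressures would have to agree. The main work is to show that the ends {\it are} in
equilibrium whenever the current vanishes in the limit $L\to\infty$. Nothing is
known about relaxation inside the sample, so this has to be deduced from the
smallness of the entropy production alone. For a classical chain of fixed length,
vanishing entropy production was shown to force equilibrium in~\cite{EPR}.

The material is arranged in the following way.
\begin{itemize}
\item Section~\ref{model} describes the model and lists the equilibrium results
which we use. Section~\ref{results} contains the statements.
\item In Section~\ref{proofs} we derive the results on transport from
Theorem~\ref{local}, which asserts local equilibrium at the contacts.
\item Theorem~\ref{local} is proved in Section~\ref{prooflocal}. We first show
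that the outgoing fields of a lead satisfy the KMS condition against all
observables. This only concerns energies in the band of the lead. Causality and
the interaction then extend the KMS condition to all energies.
\item Section~\ref{conclusion} discusses what remains open. The Appendix proves
an entropy inequality whose constants do not depend on the sample.
\end{itemize}

\section{The model}\label{model}

We use the partitioned setting of~\cite{CMP2} with a linear sample. The electrons
are either spinless ($q=1$) or have spin $\sigma\in\{\uparrow,\downarrow\}$
($q=2$). We write $\bar\sigma$ for the spin opposite to $\sigma$.

\subsection{The one-particle setup}

The sample is $\cS=\{1,\dots,L\}$ with $L\ge2$. It has hopping amplitude $-1$ and
a real potential $v_1,\dots,v_L$. The lead $\alpha\in\{\ell,r\}$ is given by a
Hilbert space $\fh_\alpha$, a bounded self-adjoint operator $h_\alpha$ and a unit
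vector $\psi_\alpha$. The tunneling Hamiltonian connects $\psi_\ell$ to the site
$1$ and $\psi_r$ to the site $L$, with real amplitudes $d_\ell,d_r\neq0$. All
these operators act trivially on the spin. Our only assumption on the leads is
the following.

\begin{quote}
{\bf(A)} On some non-empty open interval $\cI_\alpha$, the absolutely continuous
part of the spectral measure of $h_\alpha$ for $\psi_\alpha$ has a smooth and
strictly positive density $\varrho_\alpha$.
\end{quote}

Tight-binding leads satisfy (A). Their bands may be narrow, and need not overlap
with each other or with the band of the sample.

Only the cyclic subspace of $\psi_\alpha$ is coupled to the sample, so we assume
that $\psi_\alpha$ is cyclic. Orthonormalizing the vectors
$h_\alpha^k\psi_\alpha$ turns $h_\alpha$ into a Jacobi matrix. The one-particle
space thus becomes $\fh=\ell^2(\zz)\otimes\cc^q$. The left lead occupies the sites
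$x\le0$, the right lead the sites $x>L$, and $\psi_\ell=|0\rangle$,
$\psi_r=|L+1\rangle$. The coupled one-particle Hamiltonian is a bounded Jacobi
matrix with diagonal entries $v_x$ and hopping amplitudes $\kappa_x\neq0$ between
$x$ and $x+1$. Here $\kappa_0=d_\ell$, $\kappa_L=d_r$ and $\kappa_x=-1$ for
$1\le x<L$.

\subsection{The many-body setup}

\subsubsection{The interacting dynamics}

Let $\cA=\CAR(\fh)$, with gauge group $\vartheta$, and set
$N_{x\sigma}=a_{x\sigma}^*a_{x\sigma}$, $N_x=\sum_\sigma N_{x\sigma}$. An element
of $\cA$ is local if it is a polynomial in the $a^\#_{x\sigma}$. The Hamiltonian is
\begin{equation}\label{K}
K=\sum_{x,\sigma}\kappa_x(a^*_{x\sigma}a_{x+1\sigma}+a^*_{x+1\sigma}a_{x\sigma})
+\sum_xv_xN_x+U\sum_{x=1}^LN_{x\uparrow}N_{x\downarrow}
+V\sum_{x=1}^{L-1}N_xN_{x+1},
\end{equation}
where $U=0$ if $q=1$. {\it We always assume that $(U,V)\neq(0,0)$.} The
$t$--$V$ chain is the case $q=1$, and the Hubbard chain is the case $q=2$, $V=0$.
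We denote by $\tau$ the dynamics on $\cA$ and by $\delta=\ii[K,\,\cdot\,]$ its
generator.

We also allow $L=\infty$, with a bounded potential and no right lead. The
{\it homogeneous chain} has $\kappa_x=-1$, $v_x=0$ and the interaction on all of
$\zz$; its generator is $\delta_{\rm h}$. All these dynamics obey Lieb-Robinson
bounds~\cite{NSY}. In particular, if the coefficients in~\eqref{K} converge
pointwise and boundedly, then $\tau^t(A)$ converges in norm for each $A\in\cA$,
locally uniformly in $t$.

\subsubsection{Equilibrium states}

A $(\beta,\mu)$-KMS state is a $\beta$-KMS state of
$t\mapsto\tau^t\circ\vartheta^{-\mu t}$, with $0<\beta<\infty$. We use three
known facts about chains with bounded, finite range, gauge-invariant interactions.

\begin{itemize}
\item[(E1)] The $(\beta,\mu)$-KMS state is unique. This is the uniqueness theorem
for UHF algebras with bounded surface energy~\cite{Ar2,Ki,Sa}. Hence this state
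is weak-$*$ continuous under pointwise bounded convergence of the coefficients
\cite[Proposition~5.3.25]{BR}.
\item[(E2)] For translation invariant interactions, local elements are entire
analytic for the dynamics. The specific free energy and the equilibrium
expectations of local observables are real analytic in the coupling
constants~\cite{Ar1}.
\item[(E3)] In finite volume Gibbs states, truncated correlations of
gauge-invariant local observables decay faster than any power of the distance,
uniformly in the volume and locally uniformly in the coupling constants
\cite[Theorem~1]{KK}.
\end{itemize}
The references for (E2) and (E3) concern spin chains. They apply to even
observables through the Jordan-Wigner transformation. The estimate giving entire
analyticity also covers odd elements, since it only uses that an interaction term
commutes with elements of disjoint support. We denote by $\omega_{\beta,\mu}$ the
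KMS state of the homogeneous chain.

\subsubsection{Initial states, steady states and entropy production}

Let $L<\infty$. An {\it initial state} $\st$ is the product of the
$(\beta_\alpha,\mu_\alpha)$-KMS states of the two isolated leads and of an
arbitrary gauge-invariant state of the sample. Put
$F(E)=(1+\e^{\beta_\ell(E-\mu_\ell)})^{-1}$. As noted in
\cite[Section~2.2]{CMP2}, for all $A\in\cA$ and all $f$ in the left lead,
\begin{equation}\label{initKMS}
\langle A\,a^*(F(h_\ell)f)\rangle=\langle a^*((1-F(h_\ell))f)\,A\rangle .
\end{equation}
A non-equilibrium steady state (NESS) is a weak-$*$ limit point, as
$t\to\infty$, of the averages
\[
\overline\omega_t=\frac1t\int_0^t\langle\tau^s(\,\cdot\,)\rangle\,\dd s
\]
for some initial state~\cite{Ru}. Such states exist and are invariant under $\tau$
and $\vartheta$. Our results apply to all of them.

Let $H_T$ be the second quantized tunneling Hamiltonian, and $H_\alpha$,
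$N_\alpha$ the Hamiltonian and the particle number of lead $\alpha$. The fluxes
out of this lead are the local observables $J_\alpha=-\ii[H_T,N_\alpha]$ and
$\Phi_\alpha=-\ii[H_T,H_\alpha]$. If $K_\cS$ and $N_\cS$ refer to the isolated
sample, then
\begin{equation}\label{balance}
\delta(N_\cS)=J_\ell+J_r,\qquad\delta(K_\cS+H_T)=\Phi_\ell+\Phi_r .
\end{equation}
The particle and energy currents of a NESS $\omega$ are
$I(\omega)=\omega(J_\ell)$ and $\Phi(\omega)=\omega(\Phi_\ell)$. Thus $I(\omega)$
is a Ces\`aro limit of the current given by the Jauho-Meir-Wingreen formula
\cite[Theorem~3.1]{CMP2}.

Let $\rho_t$ be the density matrix of the sample at time $t$. We write $S(\rho)$
for the von Neumann entropy and $S(\rho|\rho')=\tr\,\rho(\log\rho-\log\rho')$.
The entropy produced up to time $t$ is
\begin{equation}\label{Ent}
\Ent(t)=S(\rho_t)-S(\rho_0)
-\sum_\alpha\beta_\alpha\int_0^t
\langle\tau^s(\Phi_\alpha-\mu_\alpha J_\alpha)\rangle\,\dd s .
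\end{equation}
It is a relative entropy~\cite{JP1,ELV}, hence non-negative (see the Appendix).
By~\eqref{balance}, along a sequence of times defining a NESS $\omega$ the ratio
$\Ent(t)/t$ converges to
\begin{equation}\label{Ep}
\Ep(\omega)=(\beta_r-\beta_\ell)\,\Phi(\omega)
+(\beta_\ell\mu_\ell-\beta_r\mu_r)\,I(\omega)\ge0 .
\end{equation}

\section{Main results}\label{results}

The leads, the amplitudes $d_\alpha$ and the couplings $U,V$ are fixed throughout.

\subsection{Failure of the laws of Fourier and Ohm}

\begin{theorem}[Ballistic transport]\label{main}
Let the sample be the Hubbard chain or the $t$--$V$ chain, with
$v_1=\dots=v_L=0$. The infima below are taken over all $L\ge2$ and all NESS
$\omega$.
\begin{itemize}
\item[\rm(i)] Fix $\beta_\ell$ and $\mu_\ell=\mu_r=\mu$. For all $\beta_r$ outside
a locally finite subset of $(0,\infty)$,
\[
\inf\,(\beta_r-\beta_\ell)\bigl(\Phi(\omega)-\mu I(\omega)\bigr)>0 .
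\]
For the half-filled $t$--$V$ chain, $\mu=V$, this holds for every
$\beta_r\neq\beta_\ell$.
\item[\rm(ii)] Fix $\beta_\ell=\beta_r=\beta$ and $\mu_\ell$, and let the
interaction be repulsive. For all $\mu_r$ outside a locally finite subset of $\rr$,
\[
\inf\,(\mu_\ell-\mu_r)\,I(\omega)>0 .
\]
For an attractive interaction the same is true for all $\beta$ with at most one
exception.
\end{itemize}
\end{theorem}

\begin{remark}
The exceptional sets do not depend on the leads, and every sufficiently small
non-zero bias lies outside them. The norms of $J_\ell$ and $\Phi_\ell$ do not
depend on $L$, so the currents in the theorem are of exact order $1$.
\end{remark}

\begin{remark}
In this generality the theorem is false for $U=V=0$. If the spectrum of a lead is
disjoint from $[-2,2]$, the Landauer-B\"uttiker current is exponentially small in
$L$. An arbitrarily weak interaction makes such a device ballistic.
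\end{remark}

\subsection{A Mazur criterion for open systems}

A {\it local conservation law} is a pair $Q_0,P_0$ of self-adjoint,
gauge-invariant local observables whose translates satisfy
\begin{equation}\label{law}
\delta_{\rm h}(Q_x)=P_x-P_{x+1}.
\end{equation}
We call $p(\beta,\mu)=\omega_{\beta,\mu}(P_0)$ its {\it pressure}, and write
$p_\alpha=p(\beta_\alpha,\mu_\alpha)$. Since the zeros of a non-zero real analytic
function on an interval form a locally finite set, Theorem~\ref{main} follows
from~\eqref{Ep} and the next two results.

\begin{theorem}[The pressure criterion]\label{criterion}
Suppose that the homogeneous chain has a local conservation law with
$p_\ell\neq p_r$. Then there is $\eta>0$ with the following property. For all
$M,R\ge0$ there is $c>0$ such that
\[
\Ep(\omega)\ge c
\]
for every $L\ge2$, every potential with $\max_{x\in\cS}|v_x|\le M$ and
$\sum_{R<x\le L-R}|v_x|\le\eta$, and every NESS $\omega$.
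\end{theorem}

Thus barriers of any height near the contacts are allowed, as well as weak
impurities in the bulk.

\begin{proposition}\label{pressure}
The Hubbard chain and the $t$--$V$ chain have a local conservation law whose
pressure is real analytic and has the following properties.
\begin{itemize}
\item[\rm(i)] For each $\mu$ the function $\beta\mapsto p(\beta,\mu)$ is not
constant. For the $t$--$V$ chain and each $\zeta\in\rr$, the function
$\beta\mapsto p(\beta,V+\zeta/\beta)$ is strictly decreasing.
\item[\rm(ii)] The function $\mu\mapsto p(\beta,\mu)$ is non-constant for every
$\beta$ in the repulsive case, and for all $\beta$ but at most one in the
attractive case.
\end{itemize}
\end{proposition}

\begin{remark}
By Eq.~\eqref{mazur} below, the derivatives of $p$ are the overlaps of $Q$ with
the energy and particle currents. These are the quantities which enter Mazur's
bound. Hence, whenever a local charge gives a positive Mazur bound for one of
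these currents, Theorem~\ref{criterion} applies to an open and dense set of
reservoir parameters.
\end{remark}

\subsection{The junction of a free and an interacting chain}

\begin{theorem}[Persistent current at a junction]\label{junction}
Let $L=\infty$, and let $v_x=0$ for all large $x$. Let $\st$ be the product of the
$(\beta_\ell,\mu_\ell)$-KMS state of the isolated lead and of the
$(\beta_r,\mu_r)$-KMS state of the isolated half-infinite sample. If the
homogeneous chain has a local conservation law with $p_\ell\neq p_r$, then
\[
\liminf_{t\to\infty}\frac1t\int_0^t\bigl\langle\tau^s\bigl(
(\beta_r-\beta_\ell)\Phi_\ell+(\beta_\ell\mu_\ell-\beta_r\mu_r)J_\ell
\bigr)\bigr\rangle\,\dd s>0 .
\]
\end{theorem}

\begin{remark}
The XX--XXZ junction in zero field is the case $q=1$, $\kappa_x=-1$, $v_x=V$ for
$x\le0$, $v_1=V/2$, $v_x=0$ for $x\ge2$, and $\mu_\ell=\mu_r=V$. By
Proposition~\ref{pressure}(i), its mean energy current does not decay, for any
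anisotropy and any two different temperatures. For thermal initial states of this
junction, this decides the question raised in~\cite{Bi1,Bi2}.
\end{remark}

\subsection{Local equilibrium at the contacts}

The last result holds for every chain of the form~\eqref{K}, whether or not it is
integrable or disordered. Consider a sequence of samples with finite lengths
$L_n\to L\in\{2,3,\dots,\infty\}$ and uniformly bounded potentials $v^{(n)}$ which
converge pointwise to $v$. Let $\omega^\ell$ be the $(\beta_\ell,\mu_\ell)$-KMS
state of the limiting coupled system, which has length $L$ and potential $v$.

\begin{theorem}[Local equilibrium]\label{local}
Choose any initial state for the $n$-th system, and times $t_n\to\infty$. If
$\Ent^{(n)}(t_n)/t_n\to0$, then $\overline\omega^{(n)}_{t_n}\to\omega^\ell$ in the
weak-$*$ topology. In particular, if $\omega_n$ is a NESS of the $n$-th system and
$\Ep(\omega_n)\to0$, then $\omega_n\to\omega^\ell$.
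\end{theorem}

By reflection, the same holds at the right contact. Thus a long wire either
produces entropy at a rate of order one, or its ends take the temperatures and
chemical potentials of the leads. These are the boundary conditions usually
imposed on macroscopic transport equations. Without interaction the theorem fails,
because bound states retain their initial occupation.

\section{Proofs}\label{proofs}

In this section we take Theorem~\ref{local} for granted.

\subsection{Proof of Theorem~\ref{criterion}}

Set $C_Q=\sum_x\|[N_0,Q_x]\|$ and choose $\eta>0$ with $C_Q\eta<|p_\ell-p_r|$.
Suppose that the claim fails for some $M,R$. Then there are lengths $L_n$,
admissible potentials $v^{(n)}$ and NESS $\omega_n$ with $\Ep(\omega_n)\to0$.
Passing to a subsequence, we may assume that $L_n\to L\le\infty$, and that
$v^{(n)}_x$ and $v^{(n)}_{L_n+1-x}$ converge for each $x$. Theorem~\ref{local}
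then applies at both contacts.

Let first $L=\infty$. If $y$ is large enough and $y\le x<L_n-y$, then in the
$n$-th system
\[
\delta(Q_x)=P_x-P_{x+1}+\ii\sum_{R<z\le L_n-R}v_z^{(n)}[N_z,Q_x].
\]
We sum over these $x$ and use the invariance of $\omega_n$. For large $n$ this gives
\begin{equation}\label{drop}
|\omega_n(P_y)-\omega_n(P_{L_n-y})|\le C_Q\eta .
\end{equation}
By Theorem~\ref{local}, $\omega_n(P_y)\to\omega^\ell(P_y)$. The limiting potential
is summable on $x\ge1$. Hence the coefficients of the limiting system, seen from
the site $y$, converge to those of the homogeneous chain as $y\to\infty$, and (E1)
gives $\omega^\ell(P_y)\to p_\ell$. In the same way
$\lim_y\lim_n\omega_n(P_{L_n-y})=p_r$. Now~\eqref{drop} contradicts the choice of
$\eta$.

If $L<\infty$, then $\omega_n$ converges to a state $\omega$ which is
$(\beta_\alpha,\mu_\alpha)$-KMS for both values of $\alpha$. The incoming fields
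$b_-(f)$ of Section~\ref{fields} satisfy the CAR and evolve freely, so the KMS
condition gives
\[
\omega(b_-(f)b_-(f)^*)
=\langle f|(1+\e^{\beta_\alpha(h_\ell-\mu_\alpha)})^{-1}f\rangle,
\qquad f\in\cD,\quad\alpha=\ell,r .
\]
The two Fermi functions therefore agree on $\cI_\ell$. This forces
$(\beta_\ell,\mu_\ell)=(\beta_r,\mu_r)$, which contradicts $p_\ell\neq p_r$.
\qed

\subsection{Proof of Proposition~\ref{pressure}}

{\it The conservation law.} Put $\bar N_{x\sigma}=N_{x\sigma}-\frac12$ and
\[
j_{x\sigma}=\ii(a^*_{x+1\sigma}a_{x\sigma}-a^*_{x\sigma}a_{x+1\sigma}),\qquad
G_x=\ii\sum_\sigma(a^*_{x-1\sigma}a_{x+1\sigma}-a^*_{x+1\sigma}a_{x-1\sigma}).
\]
With $j_x=\sum_\sigma j_{x\sigma}$ one has $\delta_{\rm h}(N_x)=j_{x-1}-j_x$. Let
$e_x$ be the hopping term of the bond $(x,x+1)$ plus
\[
V\bar N_x\bar N_{x+1}\qquad\text{or}\qquad
\tfrac U2(\bar N_{x\uparrow}\bar N_{x\downarrow}
+\bar N_{x+1\uparrow}\bar N_{x+1\downarrow}).
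\]
Here and below the first alternative refers to the $t$--$V$ chain and the second
to the Hubbard chain. Up to a constant, the formal Hamiltonian is
$\sum_x(e_x+\mu_0N_x)$ with $\mu_0=V$ or $U/2$. Hence $\omega_{\beta,\mu}$ is the
Gibbs state of the interaction $\beta e_x-\zeta N_x$, where
$\zeta=\beta(\mu-\mu_0)$.

One has $\delta_{\rm h}(e_x)=j^E_x-j^E_{x+1}$, where
$j^E_x=\ii[e_{x-1},e_x]=G_x+G_x'$ and
\[
G'_x=V(j_{x-1}\bar N_{x+1}+\bar N_{x-1}j_x)\qquad\text{or}\qquad
G'_x=\tfrac U2\sum_\sigma(j_{x-1\sigma}+j_{x\sigma})\bar N_{x\bar\sigma}.
\]
Set $Q_x=G_x+\theta G'_x$ with $\theta=1$ or $2$. It is known that $\sum_xQ_x$
commutes with the Hamiltonian on every long ring; see~\cite{Lu,Sh}, and
\cite{ZNP} for this form of the charge. Expand $\delta_{\rm h}(Q_0)$ in normal
ordered monomials. The conservation of $\sum_xQ_x$ says that the coefficients sum
to zero along each orbit of the translations. Hence~\eqref{law} holds with a local
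$P_0$, which can be taken self-adjoint and gauge-invariant. By (E2), $p$ extends
to a real analytic function of $(\beta,\zeta)\in\rr^2$.

\medskip
{\it Proof of} (i). Write $\omega(A;B)=\omega(AB)-\omega(A)\omega(B)$ for the
truncated correlation in the equilibrium state, and
$\sus AB=\sum_x\omega(A_x;B_0)$. For self-adjoint $A$ the number $\sus AA$ is a
limit of variances per site, hence non-negative. By (E3) we may differentiate in
finite volume and pass to the limit. In the variables $(\beta,\zeta)$ this gives
$\partial_\beta p=-\sus eP$ and $\partial_\zeta p=\sus NP$.

If $\delta_{\rm h}(A_x)=B_x-B_{x+1}$, the invariance of the state gives
\[
\omega(B_x-B_{x+1};Q_0)+\omega(A_x;P_0-P_1)=0 .
\]
Multiplying by $x$ and summing, we get $\sus BQ=\sus AP$. This is the known
symmetry of charge-current correlations, see e.g.~\cite{KS}. Therefore
\begin{equation}\label{mazur}
\partial_\beta p=-\sus{j^E}Q,\qquad\partial_\zeta p=\sus jQ .
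\end{equation}

At $\beta=0$ the state is a product state of some density $n\in(0,1)$, invariant
under local gauge transformations. The monomials of $G$ move a particle by two
sites and those of $G'$ by one site, so that $\sus G{G'}=\sus{G'}G=0$. Hence
\[
\sus{j^E}Q=\sus GG+\theta\sus{G'}{G'}\ge2qn(1-n)>0\qquad\text{at }\beta=0 .
\]
The particle-hole transformation $a_{x\sigma}\mapsto(-1)^xa^*_{x\sigma}$ preserves
$Q_x$ and the states with $\zeta=0$, and it reverses $j_x$. Thus $\sus jQ=0$ at
$\zeta=0$. It follows that for fixed $\mu$ the function
$\beta\mapsto p(\beta,\mu)$ has a negative derivative at $\beta=0$.

For the $t$--$V$ chain $j^E=Q$, so $\partial_\beta p=-\sus QQ\le0$ at fixed
$\zeta$. This derivative is analytic in $\beta$ and negative at $\beta=0$. Its
zeros are thus isolated, and $p$ is strictly decreasing.

\medskip
{\it Proof of} (ii). We fix $\beta$ and let $\mu\to-\infty$. If $B$ is a product
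of $k$ annihilation operators, the KMS condition and (E2) give
\[
\omega_{\beta,\mu}(B^*A)=\e^{k\beta\mu}\,
\omega_{\beta,\mu}(A\,\tau^{\ii\beta}(B^*)),\qquad A\in\cA,
\]
where $\tau$ is now the homogeneous dynamics. Thus $\omega_{\beta,\mu}$ converges
to the vacuum, and gauge-invariant normal ordered monomials of degree at least
four have expectation $O(\e^{2\beta\mu})$. For $k=1$ we get
$\e^{-\beta\mu}\omega_{\beta,\mu}(a^*(f)a(g))\to\langle g|\e^{-\beta h}f\rangle$
for finitely supported $f,g$. Here $h$ is the one-particle Hamiltonian, with symbol
$\epsilon(k)=-2\cos k$. Let $\dd\Gamma(\fq)$ and $\dd\Gamma(\fp)$ be the quadratic
parts of $Q_0$ and $P_0$ after normal ordering. We obtain
\[
p(\beta,\mu)={\rm const}+\e^{\beta\mu}\,\tr(\fp\,\e^{-\beta h})+o(\e^{\beta\mu}).
\]

In the one-particle sector, and for Fourier kernels, Eq.~\eqref{law} reads
\[
\ii(\epsilon(k)-\epsilon(k'))\,\fq(k,k')=(1-\e^{-\ii(k-k')})\,\fp(k,k').
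\]
Hence $\fp(k,k)=\epsilon'(k)\fq(k,k)$. The formula for $Q_0$ gives
$\fq(k,k)=\epsilon'(k)(\epsilon(k)-\xi)$, where $\xi=V$ or $U$. Consequently
\[
\tr(\fp\,\e^{-\beta h})=-\frac{2q}\pi\int_{-\pi}^\pi
(2\cos k+\xi)\,\e^{2\beta\cos k}\sin^2k\,\dd k .
\]
The mean of $2\cos k$ for the weight $\e^{2\beta\cos k}\sin^2k$ vanishes at
$\beta=0$ and increases strictly with $\beta$. So the integral is positive if
$\xi>0$, and vanishes for at most one $\beta$ if $\xi<0$.
\qed

\subsection{Proof of Theorem~\ref{junction}}

Denote the integral in the statement by $\cE(t)$. We approximate the system by
samples of finite length $L$, attached to some fixed right lead with parameters
$(\beta_r,\mu_r)$. For $\rho_0$ we take the $(\beta_r,\mu_r)$-Gibbs state of
$K_\cS$. By (E1), the initial states and the dynamics converge to those of the
junction as $L\to\infty$. Equations~\eqref{balance} and~\eqref{Ent} give
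\begin{equation}\label{twoterms}
\Ent(t)+S(\rho_t|\rho_0)=\cE_L(t)-\beta_r\langle\tau^t(H_T)-H_T\rangle,
\end{equation}
where $\cE_L$ is the analog of $\cE$. The last term is bounded uniformly in $L$
and $t$.

Suppose that $\limsup_n\cE(t_n)/t_n\le0$ for some $t_n\to\infty$. Put
$m_n=\lceil\Lambda t_n\rceil$, where $\Lambda$ exceeds the Lieb-Robinson velocity.
Choose $L_n\ge2m_n$ so large that $\langle\tau^s(A)\rangle$ differs from its value
in the junction by at most $\|A\|/n$, for all $0\le s\le t_n$ and all $A$ supported
in $[-n,2m_n]$. Both terms on the left of~\eqref{twoterms} are non-negative. For
$L=L_n$ and $t=t_n$ they are therefore both $o(t_n)$, and Theorem~\ref{local}
applies.

By (E1), $\omega^\ell(P_y)\to p_\ell$ as $y\to\infty$. Fix $y$ so large that
$\Delta=\omega^\ell(P_y)-p_r\neq0$ and that $\delta(Q_x)=P_x-P_{x+1}$ holds in the
junction for $x\ge y$. The initial state of the junction is invariant under the
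decoupled dynamics. By the Lieb-Robinson bound and (E1),
$\langle\tau^s(P_{m_n})\rangle\to p_r$ uniformly in $s\le t_n$. Set
$Q^{(n)}=\sum_{y\le x<m_n}Q_x$ and $q_r=\omega_{\beta_r,\mu_r}(Q_0)$. In the
$n$-th system we then have
\[
\tr(\rho_0Q^{(n)})=m_nq_r+o(t_n),\qquad
\tr((\rho_{t_n}-\rho_0)Q^{(n)})=t_n\Delta+o(t_n).
\]
The Gibbs variational principle gives, for $\lambda\in\rr$,
\[
S(\rho_{t_n}|\rho_0)\ge\lambda\,\tr(\rho_{t_n}Q^{(n)})
-\log\tr\,\e^{\log\rho_0+\lambda Q^{(n)}} .
\]
Removing from $K_\cS$ one bond just to the right of the support of $Q^{(n)}$
changes the last term by $O(1)$. This logarithm thus equals
$m_n(\Pi(\lambda)-\Pi(0))+o(t_n)$, where $\Pi(\lambda)$ is the logarithm of the
partition function per site of the homogeneous chain at $(\beta_r,\mu_r)$, with
$\lambda\sum_xQ_x$ added to the exponent. By (E2), $\Pi$ is differentiable, and
$\Pi'(0)=q_r$. Dividing by $t_n$ and letting $n\to\infty$ we find
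\[
\lambda\Delta\le\Lambda\bigl(\Pi(\lambda)-\Pi(0)-\lambda\Pi'(0)\bigr)=o(\lambda),
\qquad\lambda\to0 .
\]
This contradicts $\Delta\neq0$.
\qed

\section{Proof of Theorem~\ref{local}}\label{prooflocal}

The assertion about NESS follows from the first one. Indeed, the weak-$*$ topology
on the states of $\cA$ is metrizable. We can thus choose $t_n\ge n$ such that
$\overline\omega^{(n)}_{t_n}$ is within $1/n$ of $\omega_n$ and
$\Ent^{(n)}(t_n)/t_n$ is within $1/n$ of $\Ep(\omega_n)$.

Let $\tau_n$ be the dynamics of the $n$-th system and $\tau$ that of the limiting
system. Passing to a subsequence, we may assume that
$\overline\omega_{t_n}^{(n)}$ converges to a state $\omega$. This state is
gauge-invariant. It is also $\tau$-invariant, because $t_n\to\infty$ and
$\tau_n\to\tau$. By (E1) it suffices to show that $\omega$ is
$(\beta_\ell,\mu_\ell)$-KMS. From now on we drop the index $\ell$, so that $h$,
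$\psi$, $d$, $\cI$, $\varrho$, $\beta$, $\mu$ refer to the left lead.

For $X,Y$ of definite parity, $[X,Y\}$ denotes the anticommutator if both are odd
and the commutator otherwise.

\subsection{Incoming and outgoing fields}\label{fields}

Fix a spin $\sigma$, which all vectors of the lead will carry, and put
$c=a^*_{1\sigma}$. For $u\in C_0^\infty(\rr)$ set
$\hat u(s)=(2\pi)^{-1}\int u(E)\e^{-\ii sE}\dd E$.

For $u\in C_0^\infty(\cI)$, let $f_u$ be the vector of the absolutely continuous
subspace of $h$ which equals $u/\sqrt\varrho$ in the spectral representation. Let
$\cD$ be the space of these vectors, and write $f^s=\e^{-\ii sh}f$. Then
\[
\|f_u\|=\|u\|_{L^2},\qquad
\langle\psi|f_u^s\rangle=2\pi\,\widehat{\sqrt\varrho\,u}(s).
\]
Each site $|x\rangle$ of the lead is a polynomial in $h$ applied to $\psi$. So by
(A), $s\mapsto\langle x|f^s\rangle$ is a Schwartz function for $f\in\cD$.

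Duhamel's formula gives
\begin{equation}\label{duhamel}
\tau^t(a^*(f^t))=a^*(f)+\ii d\int_0^t\langle\psi|f^s\rangle\,\tau^s(c)\,\dd s .
\end{equation}
Hence the norm limits
\[
b_\pm(f)=\lim_{t\to\pm\infty}\tau^t(a^*(f^t)),\qquad f\in\cD,
\]
exist. For each sign they obey the same CAR as the $a^*(f)$. In particular
$\|b_\pm(f)\|=\|f\|$, and
\begin{equation}\label{covariance}
\tau^t\circ\vartheta^s(b_\pm(f))=b_\pm(\e^{\ii(th+s)}f).
\end{equation}
The same construction for $\tau_n$ gives fields $b_\pm^{(n)}(f)$. The rate of
convergence in $t$ depends only on $f$. Therefore $b^{(n)}_\pm(f)\to b_\pm(f)$ in
norm.

\subsection{The KMS condition for the asymptotic fields}

\begin{lemma}\label{inout}
For all $A\in\cA$, $f\in\cD$ and both signs,
\[
\omega\bigl(A\,b_\pm(F(h)f)\bigr)=\omega\bigl(b_\pm((1-F(h))f)\,A\bigr).
\]
\end{lemma}

\noindent{\bf Proof.} {\it Incoming fields.} For $g\in\cD$,
Eqs.~\eqref{duhamel} and~\eqref{covariance} give
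\[
\|\tau_n^s(b_-^{(n)}(g))-a^*(g^{-s})\|
\le|d|\int_{-\infty}^{-s}|\langle\psi|g^r\rangle|\,\dd r .
\]
We apply~\eqref{initKMS} to $\tau_n^s(A)$ and $f^{-s}$. It shows that the
expectation at time $s$ of
$A\,b_-^{(n)}(F(h)f)-b_-^{(n)}((1-F(h))f)A$ tends to zero as $s\to\infty$,
uniformly in $n$. It remains to average over $[0,t_n]$ and to let $n\to\infty$.

\medskip
{\it Outgoing fields.} We shall distribute the entropy over a train of emitted
wave packets. We may assume that $A$ is local, has definite parity and satisfies
$\|A\|\le1$. By the Riesz lemma there is $w\in L^2(\cI)$ such that
\[
\omega\bigl(A\,b_+(F(h)f_u)-b_+((1-F(h))f_u)A\bigr)=\int w(E)u(E)\,\dd E,
\qquad u\in C_0^\infty(\cI).
\]
We have to show that $w=0$.

Choose $\varphi\in C_0^\infty(-1,1)$ with $\varphi\ge0$ and
$\sum_{k\in\zz}\varphi(\,\cdot+k)^2=1$. For $E\in\cI$ and small $\varepsilon>0$
put $u_\varepsilon=\varepsilon^{-1/2}\varphi((\,\cdot-E)/\varepsilon)$ and
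$f=f_{u_\varepsilon}$. Let $T$ be a positive integer multiple of
$2\pi/\varepsilon$. Since
$\int\varphi(x)^2\e^{2\pi\ii kx}\dd x=\delta_{k0}$, the vectors $f^{jT}$,
$j\in\zz$, are orthonormal. Moreover $\|(h-E)f\|\le\varepsilon$.

We work in the $n$-th system, with $t=t_n$ and $m=\lfloor t/T\rfloor-1$. For
$s\in[0,T)$ and $1\le j\le m$ set
\[
s_j=s+jT,\qquad f_j=f^{t-s_j},\qquad\tilde A_j=\tau_n^{s_j-t}(A).
\]
Seen at time $t$, the vector $f_j$ is a packet emitted at time $s_j$, and
$\tilde A_j$ is the observable $A$ at time $s_j$. Let $i<j$. Applying
\eqref{duhamel} to the vector $f^{(j-i)T}$ and the time $t-s_j$, we get
\[
\|[a^\#(f_i),\tilde A_j\}\|\le\chi((j-i)T),\qquad
\chi(r)=2\|1_Xf^r\|+2|d|\int_r^\infty|\langle\psi|f^{r'}\rangle|\,\dd r',
\]
where $X$ is the support of $A$. The function $\chi$ decays faster than any power.
Hence $\eta_T=2\sum_{k\ge1}\chi(kT)$ tends to zero as $T\to\infty$ at fixed
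$\varepsilon$.

Let $\gamma$ be one of the self-adjoint unitaries $a(f_i)+a^*(f_i)$ and
$\ii(a(f_i)-a^*(f_i))$. On even/odd elements $Y$, the map
$Y\mapsto\frac12(Y\pm\gamma Y\gamma)$ is a contraction which moves $Y$ by
$\frac12\|[\gamma,Y\}\|$. In an expansion of $Y$ in orthogonal Majorana
operators, it deletes the monomials containing $\gamma$. Applying these maps to
$\tilde A_j$ for all $i<j$, we obtain
\[
A_j\in\CAR(\{f_1,\dots,f_{j-1}\}^\perp),\qquad\|A_j\|\le1,\qquad
\|A_j-\tilde A_j\|\le\eta_T .
\]

Put $B_r=\tau_n^r(a^*(f^r))$, so that
$\tau_n^t(a^*(f_j))=\tau_n^{s_j}(B_{t-s_j})$. Lemma~\ref{entropy} and the
Cauchy-Schwarz inequality give
\[
\Bigl|\frac1m\sum_{j=1}^m\bigl\langle\tau_n^{s_j}\bigl(
F(E)AB_{t-s_j}-(1-F(E))B_{t-s_j}A\bigr)\bigr\rangle\Bigr|
\le\Bigl(\frac{4\,\Ent^{(n)}(t)}m+\beta^2\varepsilon^2\Bigr)^{1/2}+\eta_T .
\]
Averaging over $s\in[0,T)$ turns the sum into a time average over $[T,(m+1)T]$.
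We let $n\to\infty$ at fixed $T$. Then $\Ent^{(n)}(t)/m\to0$. Also,
$B_r\to b_+^{(n)}(f)$ as $r\to\infty$, uniformly in $n$. Letting $T\to\infty$
afterwards, we obtain
\[
\bigl|\omega\bigl(F(E)A\,b_+(f)-(1-F(E))\,b_+(f)A\bigr)\bigr|\le\beta\varepsilon .
\]
Since $\|(F(h)-F(E))f\|\le\beta\varepsilon/4$, it follows that
$|\int wu_\varepsilon|\le2\beta\varepsilon$. If $E$ is a Lebesgue point of $w$, then
$\varepsilon^{-1/2}\int wu_\varepsilon\to w(E)\int\varphi$ as $\varepsilon\to0$.
Hence $w=0$ almost everywhere.
\qed

\subsection{The algebra of thermal observables}

Put $\tau_\mu^t=\tau^t\circ\vartheta^{-\mu t}$. Let $\cN_0$ be the space of all
$B\in\cA$ which are entire analytic for $\tau_\mu$ and satisfy
\begin{equation}\label{N0}
\omega(A\,\tau_\mu^{\ii\beta}(B))=\omega(BA)\qquad\text{for all }A\in\cA .
\end{equation}
It contains the unit. It is an algebra, since for $B,B'\in\cN_0$
\[
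\omega(A\,\tau_\mu^{\ii\beta}(B)\tau_\mu^{\ii\beta}(B'))
=\omega(B'A\,\tau_\mu^{\ii\beta}(B))=\omega(BB'A).
\]
Like $\omega$, it is invariant under $\tau$ and $\vartheta$. By analytic
continuation it is invariant under $\tau_\mu^z$, $z\in\cc$. The complex conjugate
of~\eqref{N0} says that $\tau_\mu^{-\ii\beta}(B^*)\in\cN_0$, whence $B^*\in\cN_0$.

The norm closure $\cN$ of $\cN_0$ is thus a $\tau$-invariant $C^*$-subalgebra of
$\cA$. If $\cN=\cA$, then $\omega$ is a $(\beta,\mu)$-KMS state by definition
\cite[Definition~5.3.1]{BR}. It remains to prove that $\cN=\cA$.

For $X\in\cA$ and $u\in C_0^\infty(\rr)$ put $X[u]=\int\hat u(s)\tau^s(X)\dd s$.
We call $X$ {\it thermal on} an open set $\cJ\subset\rr$ if $X[u]\in\cN$ for all
$u\in C_0^\infty(\cJ)$. Such elements form a closed subspace containing $\cN$. By
a partition of unity the property is local in $\cJ$. If $X$ is thermal on $\cJ$,
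then $X^*$ is thermal on $-\cJ$. If $X$ is thermal on $\rr$, then $X\in\cN$,
because $X[u(\,\cdot/k)]\to X$ as $k\to\infty$ when $u(0)=1$.

Lemma~\ref{inout} and~\eqref{covariance} show that $b_\pm(f)\in\cN_0$ for
$f\in\cD$. By~\eqref{duhamel},
\[
b_+(f_u)-b_-(f_u)=2\pi\ii d\;c[\sqrt\varrho\,u].
\]
We conclude that
\begin{equation}\label{band}
a^*_{1\sigma}\text{ is thermal on }\cI\text{ for each }\sigma .
\end{equation}

\subsection{Leaving the band of the lead}

A product of two elements which are thermal only on intervals need not be thermal
anywhere. Retarded commutators behave better, because their Fourier transforms are
analytic in a half-plane. Set
\begin{equation}\label{D}
D_{x\sigma}=\ii\delta(a_{x\sigma})
=\kappa_{x-1}a_{x-1\sigma}+\kappa_xa_{x+1\sigma}+(v_x+W_{x\sigma})a_{x\sigma}.
\end{equation}
Here $W_{x\sigma}=UN_{x\bar\sigma}+V\sum_{y\in\cS,\,|y-x|=1}N_y$ for $x\in\cS$, and
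$W_{x\sigma}=0$ otherwise. Note that
\begin{equation}\label{W}
\{D_{x\sigma},a^*_{x\sigma}\}=v_x+W_{x\sigma}.
\end{equation}

\begin{lemma}\label{bracket}
Let $C$ be a local element of definite parity, supported in $\{x\ge1\}$ and
thermal on $\cJ$. Then $[a^*_{1\sigma},C\}$ and $[D^*_{1\sigma},C\}$ are thermal
on $\cJ+\cI$, while $[a_{1\sigma},C\}$ and $[D_{1\sigma},C\}$ are thermal on
$\cJ-\cI$.
\end{lemma}

\noindent{\bf Proof.} We show that $[\tau^s(c),C\}$ is thermal on $\cJ+\cI$ for
every $s\le0$. The value and the derivative at $s=0$ then give the first
assertion. The second one follows by applying the first to $C^*$ and taking
adjoints.

Write $\cI_r(E)=(E-r,E+r)$. Given $E\in\cI$ and $E'\in\cJ$, choose $r>0$ with
$\cI_r(E)\subset\cI$ and $\cI_{4r}(E')\subset\cJ$. Let
\[
u\in C_0^\infty(\cI_r(E)),\qquad g\in C_0^\infty(\cI_r(E+E')),
\]
and let $\chi\in C_0^\infty(\cJ)$ be equal to $1$ on $\cI_{3r}(E')$. Put
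$B=b_-(f)\in\cN$, where $f=f_{u/\sqrt\varrho}$.

By~\eqref{covariance}, the Arveson spectrum of $B$ for $\tau$ lies in the support
of $u$. That of $C-C[\chi]$ does not meet $\cI_{3r}(E')$. The spectrum of a product
lies in the closure of the sum of the spectra \cite[Section~3.2.3]{BR}. Therefore
\[
[B,C\}[g]=[B,C[\chi]\}[g]\in\cN .
\]
On the other hand $[a^*(f),C\}=0$, because $C$ is supported outside the left lead.
So~\eqref{duhamel} gives
\[
[B,C\}=-2\pi\ii d\int_{-\infty}^0\hat u(s)\,[\tau^s(c),C\}\,\dd s .
\]
Let $\lambda$ be a continuous linear functional on $\cA$ which vanishes on $\cN$.
The bounded continuous function $\Gamma(s)=\lambda\bigl([\tau^s(c),C\}[g]\bigr)$
then satisfies
\[
\int_{-\infty}^0\hat u(s)\Gamma(s)\,\dd s=0\qquad
\text{for all }u\in C_0^\infty(\cI_r(E)).
\]
Fix a non-zero $u_0\in C_0^\infty(\cI_{r/2}(0))$. The function
\[
z\mapsto\int_{-\infty}^0\e^{-\ii sz}\,\hat u_0(s)\Gamma(s)\,\dd s
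\]
is analytic in the upper half-plane and continuous up to the real axis. Taking
$u=u_0(\,\cdot-z)$, we see that it vanishes on $\cI_{r/2}(E)$. By the Schwarz
reflection principle it vanishes identically, so that $\hat u_0\Gamma=0$ on
$(-\infty,0]$. The zeros of $\hat u_0$ are isolated, hence $\Gamma(s)=0$ for
$s\le0$. By the Hahn-Banach theorem, $[\tau^s(c),C\}[g]\in\cN$.
\qed

\medskip
The next lemma is where the interaction is needed. For $U=V=0$ the brackets in its
proof would be scalars.

\begin{lemma}\label{firstsite}
$a_{1\sigma}\in\cN$ for each $\sigma$.
\end{lemma}

\noindent{\bf Proof.} Write $\cI=\cI_{r_0}(E_0)$. Suppose that all $a^*_{1\sigma}$
are thermal on $\cJ=\cI_r(E_0)$. By~\eqref{band} this is true for $r=r_0$. We show
that $r$ can be replaced by $r+2r_0$. By induction $a^*_{1\sigma}$ is then thermal
on $\rr$, which proves the lemma.

By~\eqref{W} and Lemma~\ref{bracket},
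$W_{1\sigma}=UN_{1\bar\sigma}+VN_2$ is thermal on $\cJ-\cI$. If $U\neq0$, we use
\[
[a^*_{1\bar\sigma},W_{1\sigma}]=-Ua^*_{1\bar\sigma}.
\]
It shows that $a^*_{1\bar\sigma}$ is thermal on $\cJ-\cI+\cI=\cI_{r+2r_0}(E_0)$.

If $U=0$, then $V\neq0$ and $N_2$ is thermal on $\cJ-\cI=\cI_{r+r_0}(0)$. We omit
the fixed spin index, so that $D_1=da_0-a_2+(v_1+VN_2)a_1$. The CAR give
\[
[D_1^*,N_2]=a_2^*,\qquad\{D_1,a_2^*\}=-1-Va_2^*a_1,\qquad[D_1,a_2^*a_1]=-a_1 .
\]
We apply Lemma~\ref{bracket} to these three identities in turn. First $a_2^*$ is
thermal on $\cI_{r+2r_0}(E_0)$. Then $a_2^*a_1$ is thermal on $\cI_{r+3r_0}(0)$.
Finally $a_1$ is thermal on $\cI_{r+4r_0}(-E_0)$, so that $a_1^*$ is thermal on
$\cI_{r+4r_0}(E_0)$.
\qed

\subsection{Propagation along the chain}

Since $\cN$ is closed and $\tau$-invariant, $\delta$ maps its local elements into
$\cN$. By~\eqref{D} and~\eqref{W},
\begin{equation}\label{step}
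a_{x\sigma}\in\cN\quad\Longrightarrow\quad
W_{x\sigma}\in\cN\quad\text{and}\quad
\kappa_{x-1}a_{x-1\sigma}+\kappa_xa_{x+1\sigma}\in\cN .
\end{equation}
Lemma~\ref{firstsite} thus gives $W_{1\sigma}\in\cN$ and
$Y_\sigma=da_{0\sigma}-a_{2\sigma}\in\cN$.

We claim that $N_2\in\cN$. If $V\neq0$, this follows from
$W_{1\sigma}=UN_{1\bar\sigma}+VN_2$. If $V=0$, then $U\neq0$ and it follows from
\[
\{\ii\delta(Y_\sigma),Y_\sigma^*\}=d^2v_0+v_2+UN_{2\bar\sigma}.
\]
Hence $a_{2\sigma}=[N_2,Y_\sigma]\in\cN$. Now $\cN$ contains the generators at two
adjacent sites. As no $\kappa_x$ vanishes, \eqref{step} shows by induction in both
directions that it contains all $a_{x\sigma}$. Thus $\cN=\cA$, and
Theorem~\ref{local} is proved.
\qed

\section{Concluding remarks and open problems}\label{conclusion}

We have shown that the conservation law responsible for the Drude weight of the
Hubbard and $t$--$V$ chains also forces a current of order one between leads,
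although the contacts break that law. The argument has three steps:
\begin{enumerate}
\item If little entropy is produced, the fields emitted into a lead satisfy the
KMS condition, whatever the size of the sample.
\item Causality and the interaction spread the KMS condition from the band of the
lead to all energies and all sites.
\item The flux of a conserved charge is constant along the wire, and cannot match
two different equilibrium values.
\end{enumerate}

Several questions are not answered by this method.

$\bullet$ {\it Linear response.} The constant $c$ in Theorem~\ref{criterion} comes
from a compactness argument. We do not obtain its value, nor a lower bound on the
current which is linear in the bias.

$\bullet$ {\it Exceptional biases.} Particle-hole symmetry gives $p_\ell=p_r$ when
$\beta_\ell=\beta_r$ and $\mu_\ell+\mu_r=2\mu_0$. This case is not covered. For the
half-filled $t$--$V$ chain, particle transport is expected to be ballistic only if
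$|V|<2$~\cite{Be}, so one should not expect Theorem~\ref{main}(ii) to hold without
exceptions. A treatment of $|V|<2$ would presumably need the quasi-local charges
of~\cite{Pr}.

$\bullet$ {\it Strong impurities.} Numerically, the XXZ chain remains ballistic in
the presence of one impurity of order one in the bulk~\cite{BMRG}.
Theorem~\ref{criterion} only covers weak bulk impurities. The general case, like
the junction of two interacting half-chains, calls for a version of
Theorem~\ref{local} without free asymptotic fields.

\appendix
\section{An entropy lemma}

The idea of dividing an extensive relative entropy among many local defects goes
back to Holley~\cite{Ho}. Here the defects are attached to orthogonal wave packets.

\begin{lemma}\label{entropy}
Let $L<\infty$ and $t\ge0$, and let $\st$ be an initial state. Let
$f_1,\dots,f_m$ be orthonormal vectors of the left lead with
$\|(h_\ell-E)f_j\|\le\varepsilon$, and let
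$A_j\in\CAR(\{f_1,\dots,f_{j-1}\}^\perp)$ satisfy $\|A_j\|\le1$. Then
\[
\sum_{j=1}^m\Bigl|\bigl\langle\tau^t\bigl(F(E)A_ja^*(f_j)
-(1-F(E))a^*(f_j)A_j\bigr)\bigr\rangle\Bigr|^2
\le4\,\Ent(t)+m\beta_\ell^2\varepsilon^2 .
\]
\end{lemma}

\noindent{\bf Proof.} {\it Reduction to finite leads.} By density we may assume
that each $A_j$ is a polynomial in operators $a^\#(g)$ with
$g\perp f_1,\dots,f_{j-1}$. Compress the lead Hamiltonians to finite dimensional
subspaces which contain the $f_j$, the lead components of these $g$, and the
vectors $\psi_\alpha$, $h_\alpha\psi_\alpha$ for each spin. The hypotheses are
preserved. When the subspaces increase to the whole leads, the compressions
converge strongly and boundedly. The dynamics and the initial states then converge,
and so do both sides of the inequality. We may thus assume that $\dim\fh<\infty$.

\medskip
{\it Change of reference state.} Let $\rho$ be the state of the whole system at
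time $t$. For a self-adjoint operator $k$ on the left lead, let $\varpi_k$ be the
product of three even states: the Gibbs state proportional to
$\e^{-\dd\Gamma(k)}$, the state $\rho_t$ of the sample, and the initial state of
the right lead. Take $k=\beta_\ell(h_\ell-\mu_\ell)$. Since the total von Neumann
entropy is conserved,
\[
S(\rho|\varpi_k)=\Ent(t).
\]
In particular $\Ent(t)\ge0$.

Let $P$ be the projection onto the span of the $f_j$ and
$z=\beta_\ell(E-\mu_\ell)$. Define $y$ by $k+y=zP+P^\perp kP^\perp$. Then
$y=-(k-z)P-P(k-z)P^\perp$, so its Hilbert-Schmidt norm satisfies
$\|y\|_2^2\le2m\beta_\ell^2\varepsilon^2$.

Put $\phi(s)=\log(1+\e^{-s})$ and $Z(\lambda)=\tr\,\phi(k+\lambda y)$. In an
eigenbasis of $k+\lambda y$, with eigenvalues $s_a$,
\[
Z''(\lambda)=\sum_{a,b}|y_{ab}|^2\,\frac{\phi'(s_a)-\phi'(s_b)}{s_a-s_b}
\le\tfrac14\|y\|_2^2,
\]
where the quotient means $\phi''(s_a)$ if $s_a=s_b$. The expectation of
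$\dd\Gamma(y)$ cancels in the sum
\[
S(\rho|\varpi_{k+y})+S(\rho|\varpi_{k-y})=2S(\rho|\varpi_k)+Z(1)+Z(-1)-2Z(0).
\]
Relative entropies are non-negative, so $\varpi=\varpi_{k+y}$ satisfies
\begin{equation}\label{budget}
S(\rho|\varpi)\le2\,\Ent(t)+\tfrac12m\beta_\ell^2\varepsilon^2 .
\end{equation}

\medskip
{\it Chain rule.} For $1\le j\le m+1$, let $\rho^{(j)}$ and $\varpi^{(j)}$ be the
restrictions of $\rho$ and $\varpi$ to $\CAR(\{f_1,\dots,f_{j-1}\}^\perp)$, and
put $S_j=S(\rho^{(j)}|\varpi^{(j)})\ge0$. We identify states with their densities
for the normalized trace; all these densities are even. Let
\[
\theta_j=2F(E)\,a^*(f_j)a(f_j)+2(1-F(E))\,a(f_j)a^*(f_j).
\]
By construction $\varpi^{(j)}=\theta_j\varpi^{(j+1)}$. Together with Pinsker's
inequality this gives
\[
S_j-S_{j+1}=S(\rho^{(j)}|\theta_j\rho^{(j+1)})
\ge\tfrac12\|\rho^{(j)}-\theta_j\rho^{(j+1)}\|_1^2 .
\]
The operator $a^*(f_j)$ commutes with $\rho^{(j+1)}$, and
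$F(E)\,a^*(f_j)\theta_j=(1-F(E))\,\theta_ja^*(f_j)$. By cyclicity of the trace,
\[
F(E)A_ja^*(f_j)-(1-F(E))a^*(f_j)A_j
\]
has zero expectation in the state $\theta_j\rho^{(j+1)}$. Its norm is at most $1$.
The $j$-th term of the sum in the lemma is therefore at most $2(S_j-S_{j+1})$. The
whole sum is at most $2S_1=2S(\rho|\varpi)$, and~\eqref{budget} ends the proof.
\qed

\end{document}
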